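\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\free}{\mathrm{free}}

\title{Concentration of Heteroskedastic Wishart-type Matrices\\ at the Tracy--Widom Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Z$ be a $p_1\times p_2$ matrix with independent entries $Z_{ij}\sim N(0,\sigma_{ij}^2)$. For every variance profile we prove
\[
\PP\Big\{\|ZZ^\top-\E ZZ^\top\|\ge \Lambda(a)+t\Big\}\le C(p_1+p_2)^4\exp\Big(-c\min\Big\{\Big(\frac{t}{\omega(a)}\Big)^{3/2},\frac{t}{\nu(a)}\Big\}\Big).
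\]
Here $a$ is a vector of weights that may be chosen freely, and $\Lambda(a)$, $\omega(a)$, $\nu(a)$ are explicit. The infimum of $\Lambda(a)$ is the spectral edge predicted by free probability, and for equal variances $\omega$ is the Tracy--Widom scale. A lower bound confines the norm to a window of the same size around this edge. The variances need not be bounded below, and their pattern need not be connected or normalized. The upper bounds follow from one inequality whose exponent is given by the Green function of a random walk attached to the profile. This inequality also controls the smallest singular value. For $d\times d$ Wigner-type matrices it gives, up to logarithms, both the mean-field edge scale $d^{-2/3}$ and the edge scale $W^{-4/5}$ of band matrices of width $W$.
\end{abstract}

\section{Introduction}

The extreme eigenvalues of random matrices with independent entries of unequal variances have been studied intensively in the past decade. For Gaussian Wigner-type matrices, the order of magnitude of the spectral norm is known for every variance profile \cite{BvH,LvHY}. In statistics the relevant object is more often the Wishart-type matrix
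\[
Y=ZZ^\top-\E ZZ^\top,\qquad Z\in\R^{p_1\times p_2},\qquad \operatorname{Var}(Z_{ij})=\sigma_{ij}^2 .
\]
It is the noise term in principal component analysis, matrix denoising and spectral clustering. Its largest eigenvalue is the level above which a sample eigenvalue can be attributed to signal. One therefore wants to know where this eigenvalue lies and how much it fluctuates.

Put $p=p_1+p_2$, $\sigma_C^2=\max_j\sum_i\sigma_{ij}^2$, $\sigma_R^2=\max_i\sum_j\sigma_{ij}^2$ and $\sigma_*=\max_{ij}\sigma_{ij}$. For Gaussian entries, Cai, Han and Zhang \cite{CHZ} proved
\begin{equation}\label{eq:chz}
\E\|Y\|\le(1+\epsilon)(2\sigma_C\sigma_R+\sigma_C^2)+C_\epsilon\Big(\sigma_R\sigma_*\sqrt{\log(p_1\wedge p_2)}+\sigma_*^2\log(p_1\wedge p_2)\Big).
\end{equation}
They showed that this rate is minimax optimal and asked for bounds that are tight for each individual profile. Santos \cite{Santos} refined the leading term.

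Later work falls into three groups. To compare them, take $p_1\asymp p_2\asymp n$ and $\sigma_*\asymp1$. In the homoskedastic case $\|Y\|$ is then of order $n$ and fluctuates on the Tracy--Widom scale $n^{1/3}$ \cite{Johnstone}.
\begin{itemize}
\item Inequalities based on free probability \cite{BBvH,BCSvH} apply to every profile and identify the correct edge, with error $n^{3/4}\log^{3/4}n$. For the upper bound on $\|ZZ^\top\|$, the error was recently reduced to $n^{2/3}\log^{1/3}n$ \cite{BKNPW}. Gaussian concentration alone cannot go below $n^{1/2}$.
\item Brailovskaya and van Handel \cite{BrvH} proved upper tail bounds for $\|Z\|$ at the Tracy--Widom scale. These are centered at the worst-case value $\sigma_C+\sigma_R$, which for a general profile exceeds the true edge by a constant factor.
\item Local laws \cite{AEK,AEKS,DY} reach the Tracy--Widom scale at the true edge, up to factors $n^\epsilon$, for mean-field profiles that satisfy lower bounds on the variances. Beyond the mean-field case, edge scales have been found for band matrices \cite{Sodin} and for classes of profiles with constant row sums \cite{LZ}.
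\end{itemize}

This paper proves non-asymptotic bounds that hold for every profile, are centered at the true edge, and reach the Tracy--Widom scale. The edge is the value of the convex program
\begin{equation}\label{eq:Lambda}
\Lambda=\inf_{a}\Lambda(a),\qquad
\Lambda(a)=\max_i\Big\{\frac1{a_i}+\sum_j\sigma_{ij}^2\frac{\sum_k\sigma_{kj}^2a_k}{1-\sum_k\sigma_{kj}^2a_k}\Big\},
\end{equation}
where $a$ ranges over the positive vectors for which all denominators are positive. This is the formula of Lehner \cite{Lehner} in the form given in \cite{PvH}. Theorem \ref{th:main} bounds the probability that $\|Y\|$ exceeds $\Lambda(a)+t$, with the Tracy--Widom exponent $t^{3/2}$. Theorem \ref{th:lower} adds the lower bound. In the setting above, if the optimal weights are $O(1/n)$ and the denominators stay away from zero, the two theorems give
\[
\|Y\|=\Lambda+O\big(n^{1/3}\log^{2/3}n\big)\qquad\text{with high probability.}
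\]

The upper bounds come from a single inequality for symmetric matrices, Theorem \ref{th:inertia}, which applies at outer and interior edges alike. In Section \ref{sec:ext} we use it to bound the smallest singular value of $Z$, and to show how the scale of the edge shrinks when the profile mixes well.

In the proof, the random matrix acts on polynomials in its own entries and is split into creation and annihilation parts. This representation, and its use together with Lehner's formula, are taken from Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW}. They bound the resulting commutator term by the total degree of the polynomial. We bound it by a local degree, which behaves like an additive functional of a random walk. We then build an approximate inverse and prove that it decays exponentially in every local degree. This step adapts the Combes--Thomas method \cite{CT} and Khas'minskii's lemma \cite{Khas}.

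\section{Main Results}\label{sec:main}

Inequalities between vectors, and expressions such as $1/a$, $\delta^2$ and $\sqrt r$, are entrywise. The entrywise product is $\circ$, the all-ones vector is $\one$, and $F_l$ is the $l$th row of a matrix $F$. The letters $C,c$ denote positive universal constants. Write $S=(\sigma_{ij}^2)$. We assume that $S$ has no zero column, since such columns can be deleted.

For $K\ge1$, a random matrix satisfies \emph{condition $(A_K)$} if its entries are independent (up to symmetry, for a symmetric matrix) and each entry is of one of two types: centered Gaussian, or symmetrically distributed with square at most $K$ times its variance. Gaussian and Rademacher entries satisfy $(A_1)$.

\subsection{Concentration at the Tracy--Widom scale}

Call $a\in(0,\infty)^{p_1}$ \emph{admissible} if $S^\top a<\one$. For such $a$ put $b=1/(\one-S^\top a)$ and
\begin{equation}\label{eq:param}
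\nu(a)=\max_{i,j}b_jS_{ij},\qquad Q(a)=\max_i\sum_jb_j^2S_{ij}\max_kS_{kj},\qquad \omega(a)=\big(Q(a)^2\|a\|_\infty+Q(a)\nu(a)\big)^{1/3}.
\end{equation}

\begin{theorem}[Wishart-type concentration at the Tracy--Widom scale]\label{th:main}
Suppose $Z$ satisfies $(A_K)$. For every admissible $a$ and every $t>0$,
\[
\PP\big\{\|ZZ^\top-\E ZZ^\top\|\ge\Lambda(a)+t\big\}\le Cp^4\exp\Big(-\frac cK\min\Big\{\Big(\frac t{\omega(a)}\Big)^{3/2},\frac t{\nu(a)}\Big\}\Big).
\]
\end{theorem}

Constant weights already remove the factor $1+\epsilon$ from \eqref{eq:chz}.

\begin{corollary}\label{cor:chz}
If $Z$ is Gaussian, then
\[
\E\|Y\|\le2\sigma_C\sigma_R+\sigma_C^2+C\sigma_*^{4/3}(\sigma_C+\sigma_R)\Big(\frac1{\sigma_C}+\frac1{\sigma_R}\Big)^{1/3}\log^{2/3}p+C\sigma_*^2\Big(1+\frac{\sigma_C}{\sigma_R}\Big)\log p .
\]
\end{corollary}

\begin{proof}
Take $a_i=1/(\sigma_C(\sigma_C+\sigma_R))$. Then $b_j\le1+\sigma_C/\sigma_R$, $\Lambda(a)\le2\sigma_C\sigma_R+\sigma_C^2$ and $Q(a)\le\sigma_*^2(\sigma_C+\sigma_R)^2$. Now integrate the tail bound.
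\end{proof}

\begin{remark}[Sharpness]
For i.i.d.\ standard Gaussian entries, these weights give
\[
\omega(a)=(\sqrt{p_1}+\sqrt{p_2})\big(p_1^{-1/2}+p_2^{-1/2}\big)^{1/3}.
\]
This is exactly the scaling constant in Johnstone's Tracy--Widom limit theorem \cite{Johnstone}. The power $3/2$ is that of the Tracy--Widom upper tail. Some logarithm is unavoidable. If $Z$ consists of $N$ large independent diagonal blocks, the rescaled top eigenvalue is asymptotically the maximum of $N$ Tracy--Widom variables, which is of order $\log^{2/3}N$.
\end{remark}

\subsection{Proof of Theorem \ref{th:main}}

The main tool is the following theorem. It is proved in Section \ref{sec:pf-inertia}.

\begin{theorem}[Inertia theorem]\label{th:inertia}
Let $X$ be a real symmetric $d\times d$ matrix satisfying $(A_K)$, and let $B_{uv}=\operatorname{Var}(X_{uv})$. Let $m\in\R^d$ have nonzero entries, and put $F_{uv}=|m_u|B_{uv}|m_v|$. Suppose that $\delta,r\in(0,\infty)^d$ satisfy
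\begin{equation}\label{eq:margin}
\delta-\delta^2-F\delta\ge r .
\end{equation}
Define
\[
\gamma_l=\max_u\frac{\big[(I-F)^{-1}(F_l\circ\delta)\big]_u}{\delta_u},\qquad \mathcal I=\min_l\frac{r_l}{\gamma_l}.
\]
Then, with probability at least $1-Cd^4e^{-\mathcal I/(192K)}$, the matrix $\diag(1/m+Bm)-X$ is invertible and has as many positive eigenvalues as $m$ has positive entries.
\end{theorem}

By \eqref{eq:margin}, the numbers $F_{uv}\delta_v/\delta_u$ are the transition probabilities of a Markov chain $(U_k)$ with killing. In particular $(I-F)^{-1}=\sum_kF^k$ has nonnegative entries. The quantity $\gamma_l$ is the largest expected value of $\sum_{k\ge0}F_{lU_k}$ over all starting points. The next lemma bounds it without using any information on how the chain spreads out.

\begin{lemma}\label{lm:crude}
In Theorem \ref{th:inertia}, $\mathcal I\ge2\min_{l,v}r_l\sqrt{r_v}/F_{lv}$.
\end{lemma}

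\begin{proof}
We have $(I-F)\delta\ge r+\delta^2\ge2\sqrt r\circ\delta$. Hence $F_l\circ\delta\le\max_v\{F_{lv}/(2\sqrt{r_v})\}\,(I-F)\delta$. Apply $(I-F)^{-1}$ to both sides.
\end{proof}

Applying Theorem \ref{th:inertia} to the symmetric dilation of $Z$ gives a bound at each edge. The proof is in Section \ref{sec:pf-edge}.

\begin{lemma}[One edge]\label{lm:edge}
Suppose $Z$ satisfies $(A_K)$, and let $D=\diag(D_i)$ be any real diagonal matrix. Fix a sign $\pm$ and a vector $a\in(0,\infty)^{p_1}$, which must be admissible if the sign is $+$. Put
\[
b^\pm(a)=\frac1{\one\mp S^\top a},\qquad \Lambda_i^\pm(a)=\frac1{a_i}\pm\big((Sb^\pm(a))_i-D_i\big),\qquad\Lambda^\pm(a)=\max_i\Lambda_i^\pm(a).
\]
For the sign $+$, let $\kappa=1$ and let $\nu,Q,\omega$ be as in \eqref{eq:param}. For the sign $-$, let $\kappa=\min_jb_j^-(a)$ and define $\nu,Q,\omega$ by \eqref{eq:param} with $b$ replaced by $\one$. Then for all $t>0$,
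\[
\PP\big\{\lambda_{\max}\big(\pm(ZZ^\top-D)\big)\ge\Lambda^\pm(a)+t\big\}\le Cp^4\exp\Big(-\frac cK\min\Big\{\Big(\frac{\kappa t}\omega\Big)^{3/2},\frac{\kappa t}\nu\Big\}\Big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Lemma \ref{lm:edge} with $D=\E ZZ^\top=\diag(S\one)$ and with both signs. We have $\Lambda^+(a)=\Lambda(a)$. Since $\one-b^-\le b^+-\one$, we also have $\Lambda^-(a)\le\Lambda(a)$. For the sign $-$, admissibility gives $\kappa\ge1/2$, and replacing $b$ by $\one$ only decreases $\nu$ and $\omega$.
\end{proof}

\subsection{Lower bounds}

Optimizing over the weights gives the window
\[
t_0=\inf_{a\ \text{admissible}}\Big\{\Lambda(a)-\Lambda+\omega(a)\log^{2/3}p+\nu(a)\log p\Big\}.
\]
The norm cannot fall below $\Lambda$ by more than a multiple of the same window.

\begin{theorem}[Two-sided bound]\label{th:lower}
Suppose $Z$ is Gaussian. For every $q\ge1$, with probability at least $1-2p^{-q}$,
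\[
\Lambda-Cqt_0\le\lambda_{\max}(Y)\le\|Y\|\le\Lambda+Cqt_0 .
\]
In particular, $\E(\|Y\|-\Lambda)^2\le Ct_0^2$.
\end{theorem}

The proof is in Section \ref{sec:pf-lower}.

\begin{remark}[Size of the window]
Let $p_1\asymp p_2\asymp n$ and $\sigma_*\le1$. If a minimizer in \eqref{eq:Lambda} has $\|a\|_\infty\lesssim1/n$ and $\|b\|_\infty\lesssim1$, then $t_0\lesssim n^{1/3}\log^{2/3}n$.

Without any condition on the minimizer, $t_0=o(\Lambda)$ whenever $\sigma_R\sigma_*\sqrt{\log p}+\sigma_*^2\log p=o(\Lambda)$. To see this, fix $\epsilon\in(0,1)$ and replace an almost optimal $a$ by $\tilde a=(1-\epsilon)/(1/a+\epsilon\Lambda\one)$. Then $\Lambda(\tilde a)\le(\Lambda(a)+\epsilon\Lambda)/(1-\epsilon)$, $\|\tilde a\|_\infty\le1/(\epsilon\Lambda)$, $\nu(\tilde a)\le\sigma_*^2/\epsilon$ and $Q(\tilde a)\le\sigma_*^2\sigma_R^2/\epsilon^2$.
\end{remark}

\begin{remark}[What is not proved]
We do not claim that $t_0$ is the exact order of the fluctuations for each profile. Section \ref{sec:wigner} shows that mixing can make them smaller. We do not obtain a limit law, and our lower bounds concern only the top edge in the Gaussian case. The logarithms involve $p_1+p_2$, whereas \eqref{eq:chz} has $p_1\wedge p_2$.
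\end{remark}

\section{Extensions}\label{sec:ext}

\subsection{The smallest singular value}

Lemma \ref{lm:edge} with $D=0$ gives a heteroskedastic Bai--Yin bound with a Tracy--Widom tail. First-order bounds of this kind for sparse bounded entries were obtained in \cite{DZ}.

\begin{corollary}
Suppose $Z$ satisfies $(A_K)$ and $\rho^2:=\min_i\sum_j\sigma_{ij}^2>\sigma_C^2$. Put $\kappa_0=1-\sigma_C/\rho$. For all $t>0$,
\[
\PP\big\{\lambda_{\min}(ZZ^\top)\le(\rho-\sigma_C)^2-t\big\}\le Cp^4\exp\Big(-\frac cK\min\Big\{\frac{\kappa_0^2\sqrt{\sigma_C\rho}\;t^{3/2}}{\sigma_*^2\sigma_R^2},\frac{\kappa_0t}{\sigma_*^2}\Big\}\Big).
\]
\end{corollary}

\begin{proof}
Take $a_i=1/(\kappa_0\sigma_C\rho)$. Then $b^-_j\ge\kappa_0$, so $-\Lambda^-(a)\ge\kappa_0\rho^2-\kappa_0\sigma_C\rho=(\rho-\sigma_C)^2$. Moreover $\nu=\sigma_*^2$, $Q\le\sigma_*^2\sigma_R^2$ and $\omega^3\le2\sigma_*^4\sigma_R^4/(\kappa_0\sigma_C\rho)$.
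\end{proof}

\subsection{Wigner-type matrices and the mixing of the profile}\label{sec:wigner}

Let $X$ and $B\ne0$ be as in Theorem \ref{th:inertia}, with $d\ge2$ and $\sigma_*^2=\max_{uv}B_{uv}$. The norm of a rectangular matrix is covered by dilation. The free model $X_\free$ is obtained by replacing the standardized entries of $X$ by a free semicircular family in a $C^*$-probability space with trace $\tau$. We use the Dyson equation in the following form \cite{Lehner,HT}.
\begin{itemize}
\item[(F)] If $D$ is real diagonal and $D-X_\free$ is positive and invertible, then the entrywise trace of $(D-X_\free)^{-1}$ is a positive diagonal matrix $\diag(m)$, and $\diag(1/m+Bm)=D$.
\end{itemize}
The matrix in (F) is diagonal because conjugation by a diagonal sign matrix preserves the law of $X_\free$.

Let $A$ be a real diagonal matrix, and let $\lambda_+$ be the top of the spectrum of $A+X_\free$. For $z=\lambda_++t$ with $t>0$, let $m=m(z)$ be given by (F) with $D=z-A$. Put $h=-m'(z)/m(z)$, $F_{uv}=m_uB_{uv}m_v$, and
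\[
\gamma(t)=\max_{l,u}\frac{\big[(I-F)^{-1}(B_l\circ m\circ h)\big]_u}{h_u}.
\]

\begin{theorem}[Edge of a Wigner-type matrix]\label{th:wigner}
\begin{enumerate}
\item For all $t>0$,
\[
\PP\{\lambda_{\max}(A+X)\ge\lambda_++t\}\le Cd^4\exp\Big(-\frac{ct}{K\gamma(t)}\Big),\qquad\text{and}\qquad\gamma(t)\le\sigma_*^2\sqrt{\frac{\|m\|_\infty}{t}}\le\frac{\sigma_*^2}t .
\]
\item Suppose $X$ is Gaussian, $A=0$, and $t\ge\log d\cdot\sup_{s\ge t}\gamma(s)$. Then for all $q\ge1$,
\[
\PP\big\{\big|\|X\|-\lambda_+\big|>Cqt\big\}\le2d^{-q}.
\]
\end{enumerate}
\end{theorem}

The proof is in Sections \ref{sec:pf-wigner} and \ref{sec:pf-lower}.

Suppose now that $A=0$ and $B\one=\one$. Then $\lambda_+=2$, and $m$ is the constant vector with $1/m+m=2+t$. Since $m\le1/(1+\sqrt t)$,
\[
\gamma(t)\le\sum_{k\ge1}(1+\sqrt t)^{-k}\max_{u,v}(B^k)_{uv}.
\]
So any heat kernel bound for the Markov matrix $B$ yields a window for the edge. Here are two examples, for Gaussian entries.
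\begin{itemize}
\item \emph{Expanding patterns.} Suppose $B_{uv}\le1/W$, and all eigenvalues of $B$ other than the largest lie in $[-1/2,1/2]$. Then $(B^k)_{uv}\le1/d+2^{2-k}/W$. Hence, with high probability,
\[
\big|\|X\|-2\big|\lesssim\frac{\log d}W+\Big(\frac{\log d}d\Big)^{2/3}.
\]
\item \emph{Band matrices.} Suppose $B$ is the kernel of the uniform step in $[-W,W]$ on the cycle of length $d>2W$. The standard estimate $(B^k)_{uv}\lesssim1/d+1/(W\sqrt k)$ gives $\gamma(t)\lesssim d^{-1}t^{-1/2}+W^{-1}t^{-1/4}$. Hence, with high probability,
\[
\big|\|X\|-2\big|\lesssim\Big(\frac{\log d}W\Big)^{4/5}+\Big(\frac{\log d}d\Big)^{2/3}.
\]
\end{itemize}
In both examples the bound of \cite{BrvH} is one-sided and of order $(\log d/W)^{2/3}$. Up to logarithms, the second example reproduces the two edge scales found by Sodin \cite{Sodin} and their crossover at $W=d^{5/6}$.

\section{Applications}

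Suppose we observe $\tilde Z=\Theta+Z$. Here $\Theta$ is a deterministic signal of unknown rank $k$, and $Z$ is Gaussian noise with a known profile. For a threshold $x$, let $\hat k(x)$ be the number of eigenvalues of $\tilde Z\tilde Z^\top-\E ZZ^\top$ that exceed $x$. The following result determines, to within a multiple of $t_0$, the smallest threshold that avoids spurious components.

\begin{theorem}\label{th:rank}
For every $\Theta$, $\PP\{\hat k(\Lambda+Ct_0)>k\}\le p^{-1}$. If $\Theta=0$, then $\PP\{\hat k(\Lambda-Ct_0)\ge1\}\ge1-p^{-1}$.
\end{theorem}

\begin{proof}
The kernel of $\Theta^\top$ has codimension $k$, and on it the quadratic forms of $\tilde Z\tilde Z^\top$ and $ZZ^\top$ agree. By the Courant--Fischer formula, the $(k+1)$st eigenvalue of $\tilde Z\tilde Z^\top-\E ZZ^\top$ is at most $\lambda_{\max}(Y)$. Both claims now follow from Theorem \ref{th:lower} with $q=2$.
\end{proof}

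Consider the heteroskedastic clustering model of \cite{CHZ}. There $p_1=n$ is the sample size, $\sigma_{ij}=\sigma_j$, and the presence of two clusters corresponds to $k=1$. Since $\Lambda(a)$ is convex and invariant under permutations of $a$, it suffices to take $a_i=y/n$. This gives
\[
\Lambda=\min_{0<y<\sigma_*^{-2}}\Big\{\frac ny+\sum_j\frac{y\sigma_j^4}{1-y\sigma_j^2}\Big\}.
\]
Put $\tilde\sigma^4=\sum_j\sigma_j^4$, and assume $\tilde\sigma^2\ge2\sqrt n\,\sigma_*^2$. The minimizer satisfies $y\le\sqrt n/\tilde\sigma^2$, so $b_j\le2$ and $Q\le4\tilde\sigma^4$. It follows that $\Lambda\asymp\sqrt n\,\tilde\sigma^2$ and
\[
\frac{t_0}\Lambda\lesssim\Big(\frac{\log p}n\Big)^{2/3}+\frac{\log p}n .
\]
The noise level, which \cite{CHZ} determines up to a constant factor, is thus located to this relative precision.

\section{Additional Proofs}

\subsection{Proof of Theorem \ref{th:inertia}}\label{sec:pf-inertia}

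We may assume $F\ne0$ and $\mathcal I\ge1$. Multiplying on both sides by $\diag(|m|^{1/2})$ preserves inertia. So we may assume that $X$ has variances $F$ and that $m=\epsilon\in\{\pm1\}^d$. Put $J=\diag(\epsilon)$ and
\[
H_s=J+s^2\diag(F\epsilon)-sX,\qquad0\le s\le1 .
\]
Since $H_0=J$, it suffices to bound the probability that some $H_s$ is singular. By \eqref{eq:margin} we have $\delta<\one$ and $r\le\one/4$. Also $\gamma_l\ge\max_vF_{lv}$, so
\begin{equation}\label{eq:rowsum}
F\one\le d\,r .
\end{equation}
Below, a vector that multiplies an operator or an element of $\mathcal H$ acts as a diagonal matrix.

\medskip\noindent\textbf{Step 1: Creation and annihilation operators.}
Index the standardized entries $\xi_e$ by the unordered pairs $e=\{u,v\}$ with $F_{uv}>0$, loops included. As $\xi_e$ is symmetric, its orthonormal polynomials satisfy
\[
\xi_eP_k=\sqrt{\beta_{k+1}}P_{k+1}+\sqrt{\beta_k}P_{k-1},\qquad\beta_0=0,\quad\beta_1=1 .
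\]
In the Gaussian case $\beta_k=k$. In the bounded case $\beta_k=(\E\xi_eP_kP_{k-1})^2\le K$; if $\xi_e$ takes finitely many values, the sequence stops at the first $k\geq 1$ with $\beta_k=0$. In all cases
\begin{equation}\label{eq:beta}
\beta_k\le Kk,\qquad|\beta_{k+1}-1|\le Kk .
\end{equation}

For a multi-index $n=(n_e)$ let $P_n=\prod_eP_{n_e}(\xi_e)$. Let $\mathcal H$ be the space of $\R^d$-valued polynomials in $(\xi_e)$, with inner product $\langle f,g\rangle=\E f^\top g$. It has the orthonormal basis $e_v\otimes P_n$. Let $c_e$ raise $n_e$ by one with coefficient $\sqrt{\beta_{n_e+1}}$, and let $N_e$ multiply $P_n$ by $n_e$. Then $\xi_e=c_e+c_e^*$, and operators with different indices $e$ commute. Multiplication by $X$ is
\[
X=L+L^*,\qquad(Lf)_v=\sum_l\sqrt{F_{lv}}\,c_{lv}f_l .
\]

View $n$ as a multigraph, and let $\psi_v(n)$ be the degree of $v$, with loops counted twice. The \emph{local degree} $V$ is the operator that multiplies $e_l\otimes P_n$ by $(F\psi(n))_l$. For $y\in\R^d$ put $\mathcal C(y)=L^*yL-\diag(Fy)$. We claim that
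\begin{equation}\label{eq:cross}
|\langle f,\mathcal C(y)g\rangle|\le K\|y\|_\infty\|V^{1/2}f\|\,\|V^{1/2}g\| .
\end{equation}
Indeed,
\[
\langle f,\mathcal C(y)g\rangle=\sum_vy_v\Big\{\sum_lF_{lv}\langle f_l,(c_{lv}^*c_{lv}-1)g_l\rangle+\sum_{l\ne u}\sqrt{F_{lv}F_{uv}}\,\langle c_{uv}^*f_l,c_{lv}^*g_u\rangle\Big\}.
\]
By \eqref{eq:beta}, the term in braces with indices $(l,u,v)$, including the case $u=l$, has absolute value at most
\[
K\cdot\sqrt{F_{lv}}\,\|N_{uv}^{1/2}f_l\|\cdot\sqrt{F_{uv}}\,\|N_{lv}^{1/2}g_u\| .
\]
Since $\sum_{l,u,v}F_{lv}\|N_{uv}^{1/2}f_l\|^2\le\|V^{1/2}f\|^2$, the Cauchy--Schwarz inequality gives \eqref{eq:cross}.

\medskip\noindent\textbf{Step 2: Truncation.}
Let $\Pi$ be the projection onto the span $\mathcal H_0$ of the basis vectors whose multi-index satisfies
\[
K(F\psi(n))_l\le r_l/12\qquad\text{for all }l .
\]
The space $\mathcal H_0$ is finite-dimensional, contains the constant vectors, and is invariant under $L^*$. For $f,g\in\mathcal H_0$, \eqref{eq:cross} and \eqref{eq:rowsum} give
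\begin{equation}\label{eq:local}
|\langle f,\mathcal C(y)g\rangle|\le\tfrac1{12}\|y\|_\infty\|r^{1/2}f\|\,\|r^{1/2}g\|,\qquad\|Lf\|^2\le2d\,\|r^{1/2}f\|^2 .
\end{equation}
In particular $\|L\Pi\|=\|\Pi L^*\|\le\sqrt d$.

Fix $s\in[0,1]$, and define operators on $\mathcal H_0$ by
\[
T=1-sJ\Pi L,\qquad\tilde H=T^*JT-s^2\Pi\,\mathcal C(\epsilon).
\]
Expanding the product shows that, for $f\in\mathcal H_0$,
\begin{equation}\label{eq:residual}
H_sf-\tilde Hf=-s\,(1-s\Pi L^*J)(1-\Pi)Lf .
\end{equation}

\medskip\noindent\textbf{Step 3: Exponential weights.}
Fix $l$ with $F_l\ne0$, and put $\alpha=1/(16\gamma_l)$. Let $w_l$ multiply $e_v\otimes P_n$ by $\exp\{\alpha(F\psi(n))_l+\alpha F_{lv}\}$, and let $\Delta_v=e^{2\alpha F_{lv}}$.

The operator $L$ maps $e_u\otimes P_n$ to a combination of the vectors $e_v\otimes P_{n+\{u,v\}}$. Such a move increases the exponent of $w_l$ by exactly $2\alpha F_{lv}$. Therefore
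\[
w_lL=\Delta Lw_l,\qquad w_lL^*=L^*\Delta^{-1}w_l .
\]
It follows that $w_l$ commutes with $\mathcal C(\epsilon)$, and that
\begin{equation}\label{eq:conj}
w_l\tilde Hw_l^{-1}=T_-^*JT_+-s^2\Pi\,\mathcal C(\epsilon),\qquad T_\pm=1-sJ\Delta^{\pm1}\Pi L .
\end{equation}
We claim that
\begin{equation}\label{eq:coercive}
\|T_\pm f\|^2\ge\tfrac16\|r^{1/2}f\|^2\qquad\text{for all }f\in\mathcal H_0 .
\end{equation}

To prove this, put $\phi=(I-F)^{-1}(F_l\circ\delta)$ and $\delta'=\frac14(\delta+16\alpha F\phi)$. Since $F\phi\le\phi\le\gamma_l\delta$, we have $0<\delta'\le\delta/2$. Since $4\alpha F_{lv}\le1/4$, we have $\Delta^2\le\one+8\alpha F_l$ and $\|\Delta^2\circ\delta'\|_\infty\le1$. Hence
\[
\delta'-F(\Delta^2\circ\delta')\ge(I-F)\delta'-4\alpha F(F_l\circ\delta)=\tfrac14(I-F)\delta\ge\tfrac14r+\delta'^2 .
\]
For real $x,y$ and $\theta>0$ we have $(x-y)^2\ge(\theta-\theta^2)x^2-\theta y^2$. Apply this to each coefficient of $T_\pm f$, with $\theta=\delta'_v$ in the $v$th coordinate. Using $s\Delta^{\pm1}\le\Delta$, we get
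\begin{align*}
\|T_\pm f\|^2&\ge\langle f,(\delta'-\delta'^2)f\rangle-\langle Lf,(\Delta^2\circ\delta')Lf\rangle\\
&\ge\tfrac14\|r^{1/2}f\|^2-\langle f,\mathcal C(\Delta^2\circ\delta')f\rangle .
\end{align*}
Now \eqref{eq:local} gives \eqref{eq:coercive}. The same argument shows that \eqref{eq:coercive} holds for $T$.

\medskip\noindent\textbf{Step 4: An approximate inverse.}
By \eqref{eq:local}, \eqref{eq:conj} and \eqref{eq:coercive},
\[
w_l\tilde Hw_l^{-1}=T_-^*(J-\mathcal K)T_+\qquad\text{with }\|\mathcal K\|\le\tfrac12 .
\]
Thus $\tilde H$ is invertible. For $o\in\{1,\dots,d\}$ let $f=\tilde H^{-1}e_o$, where $e_o$ is the constant vector. We have $T_-^*e_o=e_o$ and $w_le_o=e^{\alpha F_{lo}}e_o$. Therefore $\|T_+w_lf\|\le2e^{1/16}$. By \eqref{eq:coercive} and \eqref{eq:local},
\[
\|r^{1/2}w_lf\|\le C,\qquad\|w_lLf\|^2=\|\Delta Lw_lf\|^2\le Cd .
\]
The same argument without the weight gives $\|Tf\|\le2$ and $\|Lf\|^2\le Cd$. Hence $\|f\|\le\|Tf\|+\|Lf\|\le C\sqrt d$.

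Put $\varepsilon=e^{-\mathcal I/(192K)}$. On a basis vector that violates the $l$th constraint of Step 2, we have $w_l^2\ge e^{r_l/(96K\gamma_l)}\ge\varepsilon^{-2}$. Therefore
\[
\|(1-\Pi)Lf\|^2\le\varepsilon^2\sum_l\|w_lLf\|^2\le Cd^2\varepsilon^2 ,
\]
where the sum is over those $l$ with $F_l\ne0$. By \eqref{eq:residual}, $\|H_sf-e_o\|^2\le Cd^3\varepsilon^2$.

Let $R_s$ be the random matrix whose $o$th column is $\tilde H^{-1}e_o$. We have $\|Xf\|\le2\sqrt d\,\|f\|$ and $\|F\epsilon\|_\infty\le d$. Summing over $o$ gives the following bounds in Hilbert--Schmidt norm:
\begin{equation}\label{eq:approx}
\E\|I-H_sR_s\|_{HS}^2\le Cd^4\varepsilon^2,\qquad\E\|XR_s\|_{HS}^2+\E\|\diag(F\epsilon)R_s\|_{HS}^2\le Cd^4 .
\end{equation}

\medskip\noindent\textbf{Step 5: Conclusion.}
Take an $\varepsilon$-net of $[0,1]$ with at most $2/\varepsilon$ points. Suppose $H_{s'}x=0$ for some $s'$ and some unit vector $x$. Let $s$ be a net point with $|s-s'|\le\varepsilon$. Then
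\[
x^\top=x^\top(I-H_sR_s)+x^\top(H_s-H_{s'})R_s ,
\]
and so
\[
1\le\|I-H_sR_s\|_{HS}+\varepsilon\big(\|XR_s\|_{HS}+2\|\diag(F\epsilon)R_s\|_{HS}\big).
\]
For each net point, this event has probability at most $Cd^4\varepsilon^2$, by \eqref{eq:approx} and Markov's inequality. A union bound over the net gives $Cd^4\varepsilon$. \qed

\subsection{Proof of Lemma \ref{lm:edge}}\label{sec:pf-edge}

\noindent\textbf{Step 1: Linearization.}
Let $x=\Lambda^\pm(a)+t$. The vector $\pm Sb^\pm(a')$ is increasing in $a'$. Hence the continuous map
\[
a'\mapsto\Big(\frac1{x\mp((Sb^\pm(a'))_i-D_i)}\Big)_i
\]
sends the box $[0,a]$ into $(0,1/(1/a+t\one)]$. By Brouwer's theorem it has a fixed point $\hat a$. This point satisfies
\[
\Lambda_i^\pm(\hat a)=x,\qquad 0<\hat a_i<\min\{a_i,1/t\}\qquad\text{for all }i .
\]
Write $b=b^\pm(a)$ and $\hat b=b^\pm(\hat a)$. We apply Theorem \ref{th:inertia} to
\[
X=\begin{pmatrix}0&Z\\Z^\top&0\end{pmatrix},\qquad m=(\pm\hat a,\hat b),\qquad F=\begin{pmatrix}0&G\\G^\top&0\end{pmatrix},\qquad G_{ij}=\hat a_iS_{ij}\hat b_j .
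\]
Here $\diag(1/m+Bm)$ has diagonal blocks $D\pm xI$ and $I$. Taking a Schur complement, the conclusion of Theorem \ref{th:inertia} is equivalent to $\lambda_{\max}(\pm(ZZ^\top-D))<x$. It remains to find $\delta$ and $r$.

\medskip\noindent\textbf{Step 2: Slack in the rows.}
Put $t'=\kappa t/8$. We construct nonnegative vectors $\delta_R$ and $\delta_C$, with $\delta_R>0$, such that
\begin{equation}\label{eq:rowslack}
\delta_R-\delta_R^2-G\delta_C\ge t'\hat a,\qquad\delta_C-\delta_C^2-G^\top\delta_R\ge0 .
\end{equation}
Let $\eta=\one-\hat a/a\in(0,1)^{p_1}$ and $\zeta=|b-\hat b|/\hat b$. Multiplying the inequality $\Lambda_i^\pm(\hat a)-\Lambda_i^\pm(a)\ge t$ by $\hat a_i$ gives
\begin{equation}\label{eq:eta}
\eta\ge t\hat a+G\zeta .
\end{equation}
The identity $|1/b-1/\hat b|=S^\top(a-\hat a)$ becomes
\begin{equation}\label{eq:zeta}
\frac\zeta{\one\pm\zeta}=G^\top\frac\eta{\one-\eta}.
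\end{equation}

\emph{The sign $+$.} Let $\vartheta=G^\top(\eta+\eta^2)$. By \eqref{eq:zeta}, $\vartheta<\one$ and $\zeta\ge\vartheta+\vartheta^2$. Take $\delta_R=(\eta+\eta^2)/4$ and $\delta_C=(\vartheta+\vartheta^2)/4$. Then
\[
\delta_R-\delta_R^2\ge\eta/4,\qquad\delta_C-\delta_C^2\ge\vartheta/4=G^\top\delta_R,\qquad\delta_C\le\zeta/4 .
\]
Together with \eqref{eq:eta}, this gives \eqref{eq:rowslack}.

\emph{The sign $-$.} Now $\sum_iG_{ij}=1-\hat b_j$ and $\hat b_j\ge\kappa$. Fix $j$. Let $U,U'$ be independent random variables that equal $\eta_i$ with probability $G_{ij}$, and equal $0$ with probability $\hat b_j$. By \eqref{eq:zeta}, $\E(1-U)^{-1}=(1-\zeta_j)^{-1}$. Moreover,
\begin{align*}
\E(1-U)\;\E\frac1{1-U}-1&=\frac12\,\E\frac{(U-U')^2}{(1-U)(1-U')}\\
&\ge\kappa\,\E\frac{U^2}{1-U}\ge\kappa\,\E U^2\;\E\frac1{1-U}.
\end{align*}
The first inequality keeps only the outcomes in which $U$ or $U'$ vanishes. The second is Chebyshev's association inequality. Dividing by $\E(1-U)^{-1}$ gives
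\[
\zeta\ge G^\top(\eta+\kappa\eta^2).
\]
Take $\delta_R=\frac\kappa8(\eta+\frac\kappa2\eta^2)$ and $\delta_C=\frac\kappa8G^\top(\eta+\kappa\eta^2)$. By Jensen's inequality and \eqref{eq:eta},
\begin{gather*}
\delta_C^2\le\tfrac{\kappa^2}{16}G^\top\eta^2=\delta_C-G^\top\delta_R,\\
\delta_R-G\delta_C\ge t'\hat a+\tfrac{\kappa^2}{16}\eta^2\ge t'\hat a+\delta_R^2 .
\end{gather*}
This gives \eqref{eq:rowslack}.

\medskip\noindent\textbf{Step 3: Slack in the columns.}
Let $\bar b=b$ for the sign $+$, and $\bar b=\one$ for the sign $-$. In both cases $\hat b\le\bar b$. Put
\[
\nu_j=\bar b_j\max_iS_{ij},\qquad\mu=\min\{t'/Q,\,1/\nu\},\qquad\chi_j=\mu\nu_j/2 .
\]
Then $0<\chi_j\le1/2$, and $G\chi\le t'\hat a/2$ by the definition of $Q$. The map $\delta\mapsto\delta-\delta^2-F\delta$ is concave in each entry. Averaging $(\delta_R,\delta_C)$ with $(0,\chi)$ therefore shows that \eqref{eq:margin} holds with
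\[
\delta=\tfrac12(\delta_R,\ \delta_C+\chi),\qquad r=\tfrac14(t'\hat a,\ \chi).
\]
Since $G_{ij}\le\hat a_i\nu_j$, Lemma \ref{lm:crude} gives
\[
\mathcal I\ge c\min\Big\{t'\sqrt{\frac\mu\nu},\ \mu\sqrt{\frac{t'}{\|\hat a\|_\infty}}\Big\}
\ge c\min\Big\{\frac{t'^{3/2}}{\sqrt{Q\nu}},\ \frac{t'^{3/2}}{Q\sqrt{\|a\|_\infty}},\ \frac{t'}\nu\Big\}.
\]
In the last step we used $\|\hat a\|_\infty\le\min\{\|a\|_\infty,1/t'\}$. The right side is at least $c\min\{(t'/\omega)^{3/2},t'/\nu\}$. \qed

\subsection{Proof of the first part of Theorem \ref{th:wigner}}\label{sec:pf-wigner}

Each $m_l(z)$ has the form $\int(z-\lambda)^{-1}\mu_l(d\lambda)$ for a probability measure $\mu_l$ on $(-\infty,\lambda_+]$. Put $\tilde h=m''/(2m)$. This representation gives $m\le\one/t$, $h>0$ and $0<\tilde h\le h/t$. Differentiating $\diag(1/m+Bm)=z-A$ twice gives
\[
(I-F)h=m,\qquad(I-F)\tilde h=h^2 .
\]
Take $\delta=\frac t4(h+t\tilde h)$. Then $\frac t4h\le\delta\le\frac t2h$, and
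\[
(I-F)\delta=\tfrac t4m+\tfrac{t^2}4h^2\ge\tfrac t4m+\delta^2 .
\]
So \eqref{eq:margin} holds with $r=tm/4$. Moreover $\gamma_l\le2m_l\gamma(t)$, and hence $\mathcal I\ge t/(8\gamma(t))$. Theorem \ref{th:inertia} gives the tail bound.

Finally, $(I-F)(h+t\tilde h)=m+th^2\ge2\sqrt{tm}\circ h$. Therefore $(I-F)^{-1}(\sqrt m\circ h)\le h/\sqrt t$, which gives the bound on $\gamma(t)$. \qed

\subsection{Proofs of the lower bounds}\label{sec:pf-lower}

We treat two cases together. In both, the entries are Gaussian.
\begin{itemize}
\item In the Wishart case, let $M=Y+\sigma_R^2I$, $\bar\Lambda=\Lambda+\sigma_R^2$ and $d=p$. Then $M$ is positive semidefinite, so $\|M\|=\lambda_{\max}(Y)+\sigma_R^2$.
\item In the Wigner case, let $M=X$ and $\bar\Lambda=\lambda_+$.
\end{itemize}
In both cases $\|M\|$ is a convex function of the standardized entries. Each entry of $M$ is a polynomial in them, of degree at most two and with nonnegative coefficients.

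The free model $M_\free$ satisfies $\|M_\free\|\ge\bar\Lambda$. This is clear in the Wigner case. In the Wishart case, let $x$ lie above the spectrum of $Y_\free$. Apply (F) to the dilation of $Z$, with diagonal blocks $xI+\E ZZ^\top$ and $I$. This produces an admissible $a$ with $\Lambda(a)=x$, so $\Lambda\le x$.

The next lemma turns an upper tail bound into a lower tail bound. The use of Haagerup's inequality to find spectral mass near a free edge follows \cite{BC,BCSvH}. The use of Ehrhard's inequality for lower deviations follows \cite{PV}.

\begin{lemma}\label{lm:lower}
Suppose $t_*\ge\bar\Lambda/d$, and $\PP\{\|M\|>\bar\Lambda+s\}\le d^{-s/t_*}$ for all $s\ge t_*$. Then $\PP\{\|M\|\le\bar\Lambda-Cqt_*\}\le d^{-q^2}$ for all $q\ge1$.
\end{lemma}

\begin{proof}
Let $\theta=(\log d)/t_*$ and $k=\lfloor\theta\bar\Lambda/8\rfloor\le d\log d$. If $k=0$, then $\bar\Lambda\le12t_*$ and the claim is trivial. So assume $k\ge1$, which gives $k\ge\theta\bar\Lambda/16$.

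A mixed Gaussian moment is a sum over pairings, and the corresponding semicircular moment keeps only the noncrossing ones. Since all coefficients are nonnegative,
\[
\E\tr M^{2k}\ge(\tr\otimes\tau)M_\free^{2k}.
\]
The semicircular Haagerup inequality \cite[Theorem 5.3.4]{BS} states that $\|P\|\le(j+1)\|P\|_{L^2(\tau)}$ for $P$ in the $j$th free chaos. Hence $\|P\|^2\le(j+1)^3\|P\|^2_{L^2(\tau)}$ for every polynomial $P$ of degree at most $j$. Applying this to each entry of $M_\free^k$ gives
\[
\|M_\free\|^{2k}\le(2k+1)^3(\tr\otimes\tau)M_\free^{2k}.
\]
Thus $U=(\|M\|/\bar\Lambda)^{2k}$ satisfies $\E U\ge d^{-1}(2k+1)^{-3}\ge d^{-C}$. On the other hand, the hypothesis gives
\[
\E U^2\le\E e^{\theta(\|M\|-\bar\Lambda)_+/2}\le2\sqrt d .
\]
By the Paley--Zygmund inequality, $U\ge d^{-C}/2$ with probability at least $d^{-C_1}$. On this event $\|M\|\ge\bar\Lambda(1-C'(\log d)/k)$. Therefore
\[
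\PP\{\|M\|>x_0\}\ge d^{-C_1},\qquad x_0=\bar\Lambda-C_2t_* .
\]

Let $\Phi$ be the standard normal distribution function. Since $\|M\|$ is convex, Ehrhard's inequality \cite{Ehrhard} shows that $\varphi(x)=\Phi^{-1}(\PP\{\|M\|\le x\})$ is concave. The last display gives $\varphi(x_0)\le\sqrt{2C_1\log d}$. For a large enough constant $C_3$ and $x_1=\bar\Lambda+C_3t_*$, the hypothesis gives $\varphi(x_1)\ge(\sqrt{C_1}+1)\sqrt{2\log d}$. By concavity,
\[
\varphi\big(x_0-(\sqrt{C_1}+q)(x_1-x_0)\big)\le-q\sqrt{2\log d}.
\]
Since $\Phi(-y)\le e^{-y^2/2}$ for $y\ge0$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Choose $a$ that attains the infimum defining $t_0$ up to a factor of $2$. For $s\ge4t_0$, Theorem \ref{th:main} gives
\[
\PP\{\|Y\|>\Lambda+s\}\le Cp^4p^{-cs/t_0}.
\]
With $t_*=C't_0$ and $C'$ large, this is at most $p^{-s/t_*}$ for all $s\ge t_*$. This proves the upper bound. Since $t_0\ge\sigma_*^2\log p$ and $\bar\Lambda\le4p\sigma_*^2$, we also have $t_*\ge\bar\Lambda/p$. Lemma \ref{lm:lower} gives the lower bound. Integrating over $q$ gives the second moment bound.
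\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{th:wigner}]
Apply the first part to $X$ and to $-X$. With $t_*=C't$ and $C'$ large, this gives $\PP\{\|X\|>\lambda_++s\}\le d^{-s/t_*}$ for all $s\ge t_*$.

The Dyson equation gives $m\ge\one/(\lambda_++t)$, so $\gamma(t)\ge\sigma_*^2/(\lambda_++t)$. Hence $t(\lambda_++t)\ge\sigma_*^2\log d$. Since $\lambda_+^2\le4d\sigma_*^2$, it follows that $t_*\ge\lambda_+/d$. Now apply Lemma \ref{lm:lower}.
\end{proof}

\end{document}
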